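# Minimax estimation of the common shape for any number of shifted curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe $J$ noisy copies of an unknown $2\pi$-periodic function. Each copy is translated by an unknown phase and recorded in white noise with the precision of $n$ design points. We determine the minimax risk for the common shape over a Sobolev ball, up to constant factors, for all $n$, all $J$ and every smoothness $s>0$. No assumption is made on the phases, and no Fourier coefficient is bounded from below. The risk follows the rate for known phases until it reaches $(\log n)/n$, and it stays there as long as $J$ is polynomial in $n$. In this range the profile likelihood estimator is optimal. For fixed $n$, the rate is $(\log\log J/\log J)^{2\max(s,1)}$. The same method gives the worst-case sample complexity of band-limited multi-reference alignment, up to a constant in the exponent.

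## 1. Introduction

A sample of curves often consists of deformed copies of one pattern. The shape invariant model of Lawton, Sylvestre and Maggio [12] describes such data by

$$
Y_{i,j}=a_jf(t_i-\theta_j)+\upsilon_j+\varepsilon_{i,j},\qquad t_i=\frac{2\pi(i-1)}n,\quad i\le n,\ j\le J. \tag{1.1}
$$

The common shape $f$ is $2\pi$-periodic and the errors are independent standard Gaussian variables. The shifts $\theta_j$, the amplitudes $a_j$ and the levels $\upsilon_j$ are unknown.

Vimond [16] proved that, for fixed $J$, the profile likelihood estimates these parameters efficiently. She also showed that it estimates a shape of smoothness $s$ at the rate $n^{-2s/(2s+1)}$ in squared error, which is the rate given by a single curve. Yet curves are pooled in order to learn the shape better, and with known shifts the rate would be $(nJ)^{-2s/(2s+1)}$. Our purpose is to find out how much of this gain survives when the shifts are unknown.

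Several authors have worked on this question. Bigot and Gadat [5] let $J\to\infty$ at a fixed noise level, with shifts drawn from a known density, and reduce the problem to a deconvolution. Al-Ghattas et al. [1] use deconvolution for functions on Euclidean space. For an unknown density, Bontemps and Gadat [7] obtain logarithmic upper and lower bounds which do not match. They leave open the rate for the shift invariant distance, which they expect to be polynomial. The closest work is that of Bigot and Gendre [6], who prove the upper bound $n^{-1}+(nJ)^{-2s/(2s+1)}$ and the optimality of its second term. They require $s\ge2$, shifts confined to a short interval, a first Fourier coefficient bounded from below, and $J\asymp n^\alpha$ with $\alpha\le1/6$.

For shapes with $K$ frequencies, the model is called multi-reference alignment. Bandeira, Niles-Weed and Rigollet [3] find the optimal dependence on the noise level when $K$ is fixed and the nonzero coefficients are bounded from below. They ask what happens without this bound, and how the answer depends on the dimension. Dou, Fan and Zhou [9] and Romanov, Bendory and Ordentlich [15] treat large dimensions for generic or random signals.

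We obtain the minimax rate for all $n$ and $J$ in the white noise version of the shifted curves model. Put

$$
\bar s=\max(s,1),\qquad \ell=\log(en),\qquad L_*=n^{1/(2\bar s-1)},
$$

and define, for $L\ge1$,

$$
\psi_n(L)=\begin{cases}
\dfrac{\ell}{n}, & L\le \ell,\\[3mm]
\dfrac{\ell^2}{nL\log^2(eL/\ell)}, & \ell<L\le L_*,\\[3mm]
\left(\dfrac{\log(eL/L_*)}{L}\right)^{2\bar s}, & L>\max(\ell,L_*).
\end{cases} \tag{1.2}
$$

Theorem 3.1 states that the minimax risk over a Sobolev ball is of order

$$
(nJ)^{-2s/(2s+1)}+\psi_n(\log(eJ)).
$$

In particular, no polynomial rate in $J$ holds uniformly at a fixed noise level. When $s>1/2$ and $J$ is at most polynomial in $n$, the same rate holds in model (1.1) with unknown nonnegative amplitudes, and Vimond's estimator attains it (Corollary 3.1). For arbitrary signals with $K$ frequencies, noise level $\sigma\geq1$ and a small fixed accuracy, the sample complexity is $(\sigma^2\log K)^{\Theta(\log K)}$ (Theorem 3.2).

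The function $\psi_n$ has an arithmetic origin. The phases of the Fourier coefficients affect the law of a randomly shifted curve only through the integer relations $\sum_kkm_k=0$ between the active frequencies. The lower bounds use sets of frequencies without short relations. The main work is to show that no shape is harder than these. This converse resembles the transference theorems for lattices [2], but the number of active frequencies is too large to serve as the dimension. We replace it by an effective dimension, which we control with a new consequence of the correlation inequalities of Ginibre [10] and of Regev and Stephens-Davidowitz [14].

Section 2 presents the model and two estimators. Section 3 contains the minimax results. The technical proofs are collected in Section 4.

## 2. The estimation method

Unless stated otherwise, the constants $c,C$ and those implied by $\lesssim$ and $\asymp$ depend only on $s$. Integrals in $\theta$ are taken with respect to the uniform probability on the circle.

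### The model in the Fourier domain

Let $c_k(f)=\int_0^{2\pi}f(t)e^{-ikt}\,dt/2\pi$ and $\|f\|^2=\sum_k|c_k(f)|^2$. The shape lies in

$$
\mathcal F_s=\Big\{f \text{ real}:\ c_0(f)=0,\ \sum_{k\in\mathbb Z}|k|^{2s}|c_k(f)|^2\le1\Big\}.
$$

We encode $f$ by the sequence $x_k=\sqrt{2n}\,c_k(f)$, $k\ge1$. Sequences carry the real inner product $\langle x,z\rangle=\Re\sum_k x_k\bar z_k$. Then $\|x\|^2=n\|f\|^2$, and $\mathcal F_s$ becomes

$$
\Theta_n=\Big\{x:\ \sum_{k\ge1}k^{2s}|x_k|^2\le n\Big\}.
$$

A shift acts by $(S_\theta x)_k=e^{-ik\theta}x_k$. The white noise version of (1.1) is

$$
dY_j(t)=\big(a_jf(t-\theta_j)+\upsilon_j\big)\,dt+\sqrt{2\pi/n}\,dW_j(t).
$$

After removing the zero frequency, which contains the levels, it reads

$$
y_j=a_jS_{\theta_j}x+\xi_j,\qquad j=1,\dots,J. \tag{2.1}
$$

The real and imaginary parts of the $\xi_{j,k}$ are independent standard Gaussian variables. Here $n\ge1$ may be any real number, so other noise levels and radii are obtained by scaling.

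In model (1.1) we assume $s>1/2$ and $n\ge3$, and we put $y_{j,k}=\sqrt{2/n}\sum_{l}Y_{l,j}e^{-ikt_l}$ for $1\le k<n/2$. These coefficients satisfy (2.1) with an additional aliasing term $\beta_j$. By the Cauchy–Schwarz inequality,

$$
\|\beta_j\|^2\le 2na_j^2\sum_{1\le k<n/2}\Big(\sum_{p\equiv k\ (n),\ p\ne k}|c_p(f)|\Big)^2\lesssim a_j^2n^{1-2s}\le a_j^2. \tag{2.2}
$$

For trigonometric polynomials of degree less than $n/2$, the two models are equivalent.

### Identifiability and the loss

The amplitudes satisfy $a_j\ge0$ and, as in [16], $\sum_ja_j^2=J$. The shape is defined only up to a shift. We therefore use the distance

$$
\rho(x,x')=\min_\theta\|x-S_\theta x'\|
$$

between orbits, and the loss

$$
d^2(\hat f,f)=\min_\theta\|\hat f-f(\cdot-\theta)\|^2=\rho^2(\hat x,x)/n.
$$

The *shifted curves model* is (2.1) with all $a_j=1$. Its minimax risk is

$$
\mathcal R(n,J)=\inf_{\hat f}\ \sup_{f\in\mathcal F_s}\ \sup_{\theta_1,\dots,\theta_J}\mathbb E\,d^2(\hat f,f).
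$$

### The profile likelihood estimator

We keep the first $K$ frequencies, where

$$
K=\min\big(\lceil(nJ)^{1/(2s+1)}\rceil,\ \lceil n^{1/(2s)}\rceil\big).
$$

In model (1.1) we lower $K$ to $\lfloor(n-1)/2\rfloor$ if it exceeds this value. Let $(\hat a,\hat\theta,\hat x)$ minimize $\sum_j\|y_j-a_jS_{\theta_j}z\|^2$ over the admissible amplitudes, all shifts and all $z\in\mathbb C^K$. The corresponding shape $\hat f$ is the estimator of [16] with nonnegative amplitudes.

**Theorem 2.1 (Risk of the profile estimator).** *In models (1.1) and (2.1), uniformly over $f\in\mathcal F_s$ and over the other parameters,*

$$
\mathbb E\,d^2(\hat f,f)\lesssim (nJ)^{-2s/(2s+1)}+\frac{\log(en)}n .
$$

### The marginal likelihood estimator

For very large $J$ we integrate the shifts out. Let $P_x$ be the law of $S_\theta x+\xi$ with $\theta$ uniform. Its density with respect to $P_0$ is

$$
p_x(y)=\int\exp\big(\langle y,S_\theta x\rangle-\|x\|^2/2\big)\,d\theta .
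$$

We write $\mathrm{TV}(x,x')$ for the total variation distance between $P_x$ and $P_{x'}$. By convexity, $\mathrm{TV}(x,x')\le\|x-x'\|$ and $\mathrm{KL}(P_x,P_{x'})\le\|x-x'\|^2/2$.

Given a finite set $\mathcal N$ of finitely supported sequences, let $\tilde x$ maximize $\prod_jp_z(y_j)$ over $z\in\mathcal N$. The following bound is of a classical type (compare [4]).

**Proposition 2.1.** *In the shifted curves model, if $x$ is within distance $\delta$ of $\mathcal N$, then for all shifts*

$$
\mathbb E\,\mathrm{TV}^2(\tilde x,x)\le\frac{\delta^2}2+\frac{2\log|\mathcal N|}J .
$$

## 3. Minimax estimation

The expressions in (1.2) agree up to constants at their junctions. It follows that

$$
\psi_n(L)\asymp\psi_n(L')\ \text{ whenever }L\asymp L',\qquad\text{and}\qquad \psi_n(L)\gtrsim \frac1{nL^{2\bar s}}. \tag{3.1}
$$

### 3.1. The stability property

Proposition 2.1 recovers the law of a randomly shifted curve. The next result passes from this law to the shape.

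**Proposition 3.1 (Stability).** *There is a constant $C_0$ such that, for $n\ge1$, $L\ge16\ell$ and $x,x'\in\Theta_n$,*

$$
\rho^2(x,x')\ge36\,n\psi_n(L)\quad\Longrightarrow\quad \mathrm{TV}(x,x')\ge e^{-C_0L}.
$$

### 3.2. The minimax rate

**Theorem 3.1 (Minimax rate).** *Let $s>0$. For all $n\ge1$ and $J\ge1$,*

$$
\mathcal R(n,J)\asymp(nJ)^{-2s/(2s+1)}+\psi_n(\log(eJ)).
$$

*Proof.* The lower bound is Proposition 4.2. For the upper bound, put $L=\log(eJ)$ and let $A$ be a large constant. If $L\le A\ell$, then $\psi_n(L)\asymp\ell/n$ and Theorem 2.1 applies.

Suppose that $L>A\ell$. Put $\gamma=s/(2s+1)$ and $\delta^2=n(nJ)^{-2\gamma}$. The ellipsoid $\Theta_n$ has a $\delta$-net $\mathcal N\subset\Theta_n$ of finitely supported sequences with

$$
\log|\mathcal N|\lesssim(\sqrt n/\delta)^{1/s}=J\delta^2
$$

(see [11]). For $A$ large, Proposition 2.1 gives $\mathbb E\,\mathrm{TV}^2(\tilde x,x)\lesssim\delta^2\lesssim e^{-\gamma L}$.

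Apply Proposition 3.1 at $L'=\gamma L/(4C_0)$, which is at least $16\ell$ for $A$ large. By the Markov inequality,

$$
\mathbb P\big(\rho^2(\tilde x,x)\ge36n\psi_n(L')\big)\le\mathbb P\big(\mathrm{TV}(\tilde x,x)\ge e^{-\gamma L/4}\big)\lesssim e^{-\gamma L/2}.
$$

Since $\rho^2(\tilde x,x)\le4n$, the risk is at most $36\psi_n(L')+Ce^{-\gamma L/2}$. By (3.1), this is $\lesssim\psi_n(L)$. ∎

**Corollary 3.1 (The shape invariant model).** *Fix $s>1/2$ and $A>0$. For $n$ large enough and $1\le J\le n^A$, the minimax risk over $\mathcal F_s$ in model (1.1), with unknown shifts, amplitudes and levels, is of order*

$$
(nJ)^{-2s/(2s+1)}+\frac{\log n}n .
$$

*The constants depend on $s$ and $A$. The profile likelihood estimator attains this rate.*

**Remark 3.1.** Theorem 3.1 has the following consequences.

- The rate for known shifts is attainable if and only if $J\lesssim n^{1/(2s)}\ell^{-1-1/(2s)}$.
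- Beyond this threshold, no polynomial number of curves improves the order of the risk. To bring the risk down to the order $1/n$, one needs $\log J\gtrsim(\log n/\log\log n)^2$, and this suffices.
- For fixed $n$ and $J\to\infty$, the rate is $(\log\log J/\log J)^{2\max(s,1)}$. It does not depend on $s$ when $s\le1$.

**Remark 3.2.** The estimators use the value of $s$, and we make no claim about their computing time. For $J$ larger than every power of $n$, the rate is established only in white noise with equal amplitudes.

### 3.3. Band-limited shapes

Suppose that we observe $S_{\theta_j}z+\sigma\xi_j\in\mathbb C^K$, where $\|z\|\le1$. Let $J^*(K,\sigma,\epsilon)$ be the least $J$ for which some estimator satisfies $\mathbb E\rho^2(\hat z,z)\le\epsilon^2$ for all such $z$ and all shifts.

**Theorem 3.2 (Sample complexity).** *There is an absolute constant $\epsilon_0>0$ such that, for $\sigma\ge1$ and $1/K\le\epsilon\le\epsilon_0$,*

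$$
\log J^*(K,\sigma,\epsilon)\asymp D\log(\sigma^2D),\qquad\text{where } D=\frac{\log K}{\epsilon\log(1/\epsilon)}.
$$

*The implied constants are absolute.*

At a fixed accuracy, the worst-case exponent of $\sigma$ is thus of order $\log K$. For comparison, it is $6$ for generic signals [9], and $4K-2$ in the asymptotics of [3].

## 4. The proofs

We use repeatedly the following consequence of the Cauchy–Schwarz inequality. If a statistic $g$ satisfies $\mathbb E|g|^2\le V^2$ under both $P_x$ and $P_{x'}$, then

$$
|\mathbb E_xg-\mathbb E_{x'}g|\le2V\,\mathrm{TV}(x,x')^{1/2}. \tag{4.1}
$$

A *relation* is a finitely supported integer vector $m$ with $\sum_kkm_k=0$. Its *length* is $\|m\|_1$. The $k$th unit vector is denoted by $\mathbf e_k$.

### 4.1. Proofs of Theorem 2.1 and Proposition 2.1

*Proof of Theorem 2.1.* Write the retained data as $y=\mu+\beta+\xi\in\mathbb C^{KJ}$. Here $\mu=(a_jS_{\theta_j}x^K)_j$ and $x^K$ is the truncation of $x$. We have $\beta=0$ in model (2.1), and $\|\beta\|^2\lesssim J$ in model (1.1) by (2.2). The fitted vector $\hat\mu=(\hat a_jS_{\hat\theta_j}\hat x)_j$ is an orthogonal projection of $y$, so $\sqrt J\|\hat x\|=\|\hat\mu\|\le\|y\|$.

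Let $\delta=1/(n+K)$. Round each $\hat a_j$ down to a multiple of $\delta$, and each $\hat\theta_j\in[0,2\pi)$ down to a multiple of $\delta/K$. This changes $\hat\mu$ into a vector $\tilde\mu$ with $\|\tilde\mu-\hat\mu\|\le2\delta\|y\|$. Since $\sum_j\hat a_j\le J$, the number of possible rounded parameters is at most

$$
\big(e(1+1/\delta)\big)^J(1+2\pi K/\delta)^J\le e^{CJ\ell}.
$$

For each of them, $\tilde\mu-\mu$ lies in a fixed real subspace of dimension at most $2K+1$. Let $\Xi$ be the largest norm of the projections of $\xi$ on these subspaces. Gaussian concentration and a union bound give $\mathbb E\,\Xi^2\lesssim K+J\ell$.

From $\|y-\hat\mu\|\le\|y-\mu\|$ we get

$$
\|\hat\mu-\mu\|^2\le2\langle\beta+\xi,\hat\mu-\mu\rangle\le2(\|\beta\|+\Xi)\|\hat\mu-\mu\|+8\delta\|\xi\|\|y\| .
$$

As $\mathbb E\|\xi\|\|y\|\lesssim J(n+K)$, we obtain $\mathbb E\|\hat\mu-\mu\|^2\lesssim K+J\ell$.

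Next, $\max_\theta\langle\hat x,S_\theta x^K\rangle\ge0$, because this function of $\theta$ has mean zero. Also $\hat a_ja_j\ge0$ and $\sum_j\hat a_ja_j\le J$. Therefore

$$
\|\hat\mu-\mu\|^2\ge J\Big(\|\hat x\|^2+\|x^K\|^2-2\max_\theta\langle\hat x,S_\theta x^K\rangle\Big)=J\rho^2(\hat x,x^K).
$$

Hence $\mathbb E\rho^2(\hat x,x)\lesssim K/J+\ell+nK^{-2s}$, and the choice of $K$ gives the result. ∎

*Proof of Proposition 2.1.* We have $p_z(S_\theta y)=p_z(y)$, and the law of the noise is invariant under $S_\theta$. So the law of $\tilde x$ does not depend on the shifts, and we may suppose that the $y_j$ are independent with law $P_x$.

Let $H(z)=\int\sqrt{p_zp_x}\,dP_0$. Each variable $\zeta_z=H(z)^{-J}\prod_j\sqrt{p_z/p_x}(y_j)$ has mean one, so $\mathbb E\log\zeta_{\tilde x}\le\log|\mathcal N|$ by the Jensen inequality. If $z_0\in\mathcal N$ is within $\delta$ of $x$, the definition of $\tilde x$ gives

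$$
-J\,\mathbb E\log H(\tilde x)\le\log|\mathcal N|+\tfrac J2\mathrm{KL}(P_x,P_{z_0})\le\log|\mathcal N|+J\delta^2/4 .
$$

We conclude with $\mathrm{TV}^2\le1-H^2\le-2\log H$. ∎

### 4.2. Correlation inequalities

For $\tau\in[0,\infty)^K$, define

$$
g_\tau(\theta)=\exp\Big(-\sum_k\tau_k(1-\cos k\theta)\Big),\qquad Z(\tau)=\int g_\tau\,d\theta .
$$

Let $\langle\cdot\rangle_\tau$ denote the mean under the density $g_\tau/Z(\tau)$, and put

$$
\eta_k(\tau)=\langle1-\cos k\theta\rangle_\tau=-\partial_k\log Z(\tau).
$$

Parts (i)–(iii) of the next lemma are known. Part (ii) is the inequality of [14] for these densities (see Price [13]), and part (iii) is Ginibre's inequality [10]. We include short proofs, using Ginibre's duplication of variables. Part (iv) is the consequence that we need. Its constants do not depend on $K$.

**Lemma 4.1.** *The Fourier coefficients $p_\tau(q)$ of $g_\tau$ are nonnegative and even in $q$. Moreover:*

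*(i) for all $\phi\in\mathbb R^K$, $\int\exp\big(-\sum_k\tau_k(1-\cos(k\theta-\phi_k))\big)d\theta\le Z(\tau)$;*

*(ii) $p_\tau(q+k)\,p_\tau(q-k)\,p_\tau(0)^2\ge p_\tau(q)^2p_\tau(k)^2$ for all integers $q,k$;*

*(iii) $\eta_k$ is nonincreasing in every coordinate of $\tau$;*

*(iv) if $\eta_k(\tau)\le1/40$, then $\eta_k(\lambda\tau)\le32\,\eta_k(\tau)/\lambda$ for all $\lambda\ge1$.*

*Proof.* Expanding the exponential shows that $\exp(-\sum_k\tau_k(1-\cos\omega_k))$ has nonnegative Fourier coefficients $c(m)$ on the $K$-torus. Hence $p_\tau\ge0$. The integral in (i) equals $\sum c(m)\cos(m\cdot\phi)$, where the sum runs over the relations. This proves (i).

Write $p=p_\tau$. The kernel

$$
\mathcal K(\omega,\omega')=g_\tau(\omega+\omega')g_\tau(\omega-\omega')=\exp\Big(2\sum_k\tau_k(\cos k\omega\cos k\omega'-1)\Big)
$$

is positive semidefinite, by the Schur product theorem. So is $Q(u,v)=\iint e^{iu\omega-iv\omega'}\mathcal K\,d\omega\,d\omega'$. The map $(\omega,\omega')\mapsto(\omega+\omega',\omega-\omega')$ preserves the uniform measure. Thus $Q(q+k,k-q)=p(q)p(k)$ and $Q(u,u)=p(0)p(u)$. The Cauchy–Schwarz inequality for $Q$ is (ii).

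Put $\gamma=p(k)/p(0)=\langle\cos k\theta\rangle_\tau$. By (ii) and the arithmetic–geometric mean inequality,

$$
p(q+k)p(q-k)\ge\gamma^2p(q)^2,\qquad \tfrac12\big(p(q+k)+p(q-k)\big)\ge\gamma\, p(q). \tag{4.2}
$$

The second inequality says that $\cos k\theta$ and $\cos q\theta$ have a nonnegative covariance. This covariance is $-\partial_q\eta_k$, which proves (iii).

For (iv), let $\eta=\eta_k(\tau)=1-\gamma$ and $U=1-\cos k\theta$. Since $p_{2\tau}=p*p$, summing the first inequality of (4.2) over $q$ gives $\langle\cos2k\theta\rangle_{2\tau}\ge\langle\cos k\theta\rangle_\tau^2$. We apply this twice and find

$$
\langle1-\cos4k\theta\rangle_{4\tau}\le1-\gamma^4\le4\eta. \tag{4.3}
$$

The second inequality of (4.2) also says that $(\eta-U)g_\tau$ has nonnegative Fourier coefficients. The same is then true of $(\eta-U)^3g_\tau^4$, so $\langle(\eta-U)^3\rangle_{4\tau}\ge0$. Consequently

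$$
\langle(U-\eta)_+^3\rangle_{4\tau}\le\langle(\eta-U)_+^3\rangle_{4\tau}\le\eta^3,
$$

and $\langle U^2\rangle_{4\tau}\le\langle U^3\rangle_{4\tau}^{2/3}\le4\eta^2$.

Now $1-\cos2k\theta=4U-2U^2$, and a second doubling gives $1-\cos4k\theta\ge16U-40U^2$. Together with (4.3), this yields

$$
\eta_k(4\tau)\le\tfrac14\eta\,(1+40\eta).
$$

If $\eta\le1/40$, induction gives first $\eta_k(4^j\tau)\le2^{-j}/40$, and then

$$
\eta_k(4^j\tau)\le4^{-j}\eta\prod_{i\ge0}(1+2^{-i})\le8\cdot4^{-j}\eta .
$$

Part (iii) covers the intermediate values of $\lambda$. ∎

### 4.3. The separation of two orbits

All constants in this subsection are absolute. We first estimate polynomials in the distance to a fixed point. The dimension enters only through a factor $\sqrt K$, because the tensor powers of an orbit span a small space. Low rank of moment tensors plays a similar role for finite mixtures in [8].

**Lemma 4.2.** *Let $\Omega\subset\mathbb C^K$ be a union of two orbits, $x\in\mathbb C^K$ and $R>0$. Let $P$ be a real polynomial of degree at most $d$, where $d\ge1$, with $|P|\le2$ on $[0,R^2]$. There is a function $g$ such that, for every $y\in\Omega$ with $\|y-x\|\le R$,*

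$$
\mathbb E\,g(y+\sqrt2\,\xi)=P(\|y-x\|^2),\qquad \big(\mathbb E\,g(y+\sqrt2\,\xi)^2\big)^{1/2}\le\sqrt K\,\big(C(1+d/R^2)\big)^d .
$$

*Proof.* Regard $z=y-x$ as a vector of $\mathbb R^{2K}$, and let $1\le j\le d$. Along an orbit, $z^{\otimes j}$ is a trigonometric polynomial in $\theta$ of degree at most $Kj$. These tensors therefore span a space of dimension at most $2(2Kj+1)\le6Kj$. Let $\Pi_j$ be the orthogonal projection on this space. The polynomial $q_j(z)=\langle\Pi_j,z^{\otimes2j}\rangle$ equals $\|z\|^{2j}$ when $y\in\Omega$, and $\|\Pi_j\|_{HS}^2\le6Kj$.

Let $\hat q_j$ be the polynomial such that $\mathbb E\,\hat q_j(z+\sqrt2\,\xi)=q_j(z)$ for all $z$. Its Hermite expansion gives

$$
\mathbb E\,\hat q_j(z+\sqrt2\,\xi)^2=\sum_{l=0}^{2j}\frac{2^l}{l!}\|\nabla^lq_j(z)\|_{HS}^2\le6Kj\sum_{l=0}^{2j}\binom{2j}l(4j)^l\|z\|^{2(2j-l)}=6Kj\,(\|z\|^2+4j)^{2j}.
$$

Write $P(u)=\sum_{j\le d}b_j(u/R^2)^j$. Bernstein's growth inequality gives $|P(R^2\zeta)|\le2\cdot6^d$ for complex $|\zeta|\le1$, so $|b_j|\le2\cdot6^d$. We take $g=b_0+\sum_{j\ge1}b_jR^{-2j}\hat q_j(\cdot-x)$. ∎

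In the next statement, $M$ is the effective dimension.

**Proposition 4.1 (Separation).** *There is a constant $C_1$ with the following property. Let $x,x'\in\mathbb C^K$ satisfy $|x_k|=|x'_k|$ for all $k$, and let $0<r\le\rho(x,x')$. Let*

$$
N\ge\max(3,K,\|x\|,\|x\|/r),\qquad 2\le v\le N,\qquad M=\frac{\log N}{\log v}.
$$

*For $R>0$, put*

$$
\Lambda=\frac{MR}r\log\Big(e+\frac M{rR}\Big)+v^3\log N\,\log\Big(e+\frac{\log N}{r^2}\Big).
$$

*If $R\ge2\|x\|$, or if $R^2\ge C_1(\Lambda+v^3r^2)$, then $\mathrm{TV}(x,x')\ge e^{-C_1\Lambda}$.*

*Proof.* In both cases $R\ge r$. Let $\Gamma$ and $\Gamma'$ be the orbits of $x$ and $x'$, each with its uniform probability. Put $w_k=|x_k|^2/r^2$, so that $\sum_kw_k\le N^2$. For a set $A$ of frequencies, $w_A$ is the vector equal to $w$ on $A$ and to zero elsewhere.

Restricting the integral to $|\theta|\le K^{-1}(1+\lambda N^2)^{-1/2}$, we get

$$
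Z(\lambda w)\ge\frac1{6K\sqrt{1+\lambda N^2}}\ge\frac{N^{-4}}{1+\lambda}. \tag{4.4}
$$

Since $1\le M\le N-1$, this gives $Z(\lambda w)\ge N^{-5}$ for $\lambda\le M$.

*Step 1: splitting the frequencies.* Let $t_0=M/v^2$. Among the subsets of the support of $w$, choose $A$ to minimize

$$
-\log Z(t_0w_A)-\frac{t_0}{40}\sum_{k\in A}w_k ,
$$

and let $B$ be its complement. For $k\in A$, compare $A$ with $A\setminus\{k\}$. By Lemma 4.1(iii),

$$
t_0w_k\,\eta_k(t_0w_A)\le\int_0^{t_0w_k}\eta_k(t_0w_{A\setminus\{k\}}+t\mathbf e_k)\,dt=\log\frac{Z(t_0w_{A\setminus\{k\}})}{Z(t_0w_A)}\le\frac{t_0w_k}{40}.
$$

Comparing $A$ with the whole support gives $\frac{t_0}{40}\sum_Bw_k\le5\log N$. Thus

$$
\eta_k(t_0w_A)\le\frac1{40}\quad(k\in A),\qquad\sum_{k\in B}w_k\le200\,v^2\log v\le200\,v^3. \tag{4.5}
$$

*Step 2: a doubling inequality.* We have

$$
\int_{t_0}^{vt_0}\sum_{k\in A}w_k\eta_k(\lambda w_A)\,d\lambda=\log\frac{Z(t_0w_A)}{Z(vt_0w_A)}\le5\log N=5M\log v .
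$$

Hence some $t_1\in[t_0,M/v]$ satisfies $t_1\sum_Aw_k\eta_k(t_1w_A)\le5M$. Set

$$
T=2000\log N,\qquad\alpha=\lceil320M\rceil,\qquad G(\lambda)=Z(\lambda w_A+Tw_B).
$$

By (4.5) and Lemma 4.1(iii) and (iv), for all $\lambda\ge M/v$,

$$
-\frac{\lambda G'(\lambda)}{G(\lambda)}\le\lambda\sum_{k\in A}w_k\eta_k(\lambda w_A)\le160M\le\frac\alpha2. \tag{4.6}
$$

Consequently,

$$
G(\lambda)\le(\lambda'/\lambda)^{\alpha/2}G(\lambda')\qquad\text{for } M/v\le\lambda\le\lambda'. \tag{4.7}
$$

*Step 3: a function that separates the orbits.* Put

$$
\Delta_A(y)=\frac1{2r^2}\sum_{k\in A}|y_k-x_k|^2,
$$

and define $\Delta_B$ in the same way. On both orbits, $\Delta_B\le400v^3$. On $\Gamma'$, we have $\Delta_A+\Delta_B\ge1/2$. By Lemma 4.1(i),

$$
\int_{\Gamma'}e^{-\lambda\Delta_A-T\Delta_B}\le\int_\Gamma e^{-\lambda\Delta_A-T\Delta_B}=G(\lambda). \tag{4.8}
$$

Let $b=2^{14}$ and $h=\lceil\sqrt b\,R/r\rceil$. For $0\le u\le R^2/(2r^2)$, define

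$$
\Phi(u)=\Big(\frac{\sin h\omega}{h\sin\omega}\Big)^{2\alpha},\qquad\text{where }\sin^2\omega=\frac{2r^2u}{R^2},\quad 0\le\omega\le\frac\pi2 .
$$

This power of the Fejér kernel is a polynomial in $u$ of degree at most $\alpha h\lesssim MR/r$. It satisfies

$$
0\le\Phi(u)\le\min\big(1,(bu)^{-\alpha}\big),\qquad\Phi(u)\ge2^{-\alpha}\ \text{ for }u\le\frac1{20b}.
$$

The last bound holds because $h\omega\le\pi\sqrt{2bu}\le1$ for such $u$.

Put $\lambda_*=20\alpha b$ and $I=2^{-\alpha-1}G(\lambda_*)$. Then $2^\alpha\le N^{321}$ and $1+\max(\lambda_*,T)\le N^{20}$. So (4.4) gives

$$
G(\lambda_*)\ge N^{-24},\qquad I\ge N^{-346}.
$$

Consider the probability on $\Gamma$ with density proportional to $e^{-\lambda_*\Delta_A-T\Delta_B}$. By (4.6), the mean of $\Delta_A$ under it is at most $1/(40b)$. The Markov inequality yields

$$
\int_\Gamma\mathbf 1\{\Delta_A\le1/(20b)\}\,\Phi(\Delta_A)\,e^{-T\Delta_B}\ge I. \tag{4.9}
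$$

We claim that, on the other hand,

$$
\int_{\Gamma'}\mathbf 1\{\|y-x\|\le R\}\,\Phi(\Delta_A)\,e^{-T\Delta_B}\le I/100. \tag{4.10}
$$

The domain of this integral is covered by three kinds of sets.

- The set $\{\Delta_B\ge1/4\}$ contributes at most $e^{-T/4}=N^{-500}$.
- The set $\{\Delta_A\ge v/4\}$ contributes at most $(4/(bv))^\alpha\le4^{-\alpha}N^{-320}\le4^{-\alpha}G(\lambda_*)$.
- For $1\le2^j\le v$, consider the layer $\{2^j/4\le\Delta_A<2^j/2\}$. By (4.8) and (4.7) at $\lambda=\alpha2^{-j}$, it contributes at most
$$
\Big(\frac4{b2^j}\Big)^\alpha e^{\alpha/2}\,G(\alpha2^{-j})\le\Big(\frac{320e}{b2^j}\Big)^{\alpha/2}G(\lambda_*)\le2^{-j}4^{-\alpha}G(\lambda_*).
$$

The total is at most $N^{-500}+6\cdot2^{-\alpha}I$, which proves (4.10).

*Step 4: a bounded test statistic.* Given an observation $y+\xi$ with $y\in\Gamma\cup\Gamma'$, add and subtract an independent copy of $\xi$. Conditionally on $y$, this produces two independent observations $Y'$ and $Y''$, each distributed as $y+\sqrt2\,\xi$.

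Let $Q$ be a Taylor polynomial of $u\mapsto e^{-Tu}$ with error at most $N^{-500}$ on $[0,400v^3]$. A degree $\lesssim v^3\log N$ suffices. Apply Lemma 4.2 to $\Phi(\Delta_A)$ on the coordinates in $A$, with radius $R$. Apply it also to $Q(\Delta_B)$ on the coordinates in $B$, with squared radius $800v^3r^2$. The two estimators are independent given $y$. For $\|y-x\|\le R$, their product $g(Y'')$ thus has mean $\Phi(\Delta_A)Q(\Delta_B)$ and second moment at most $V^2$, where $V=e^{C\Lambda}$.

Let $\bar g$ be $g$ clipped to $[-V_1,V_1]$, where $V_1=V^2N^{500}\le e^{C'\Lambda}$. Clipping changes the mean by at most $V^2/V_1=N^{-500}$.

We use $Y'$ to discard the points far from $x$. Let $\mathcal Z$ be a $1$-net contained in the set $\{y\in\Gamma\cup\Gamma':\|y-x\|>R\}$. Each orbit has length at most $2\pi K\|x\|$, so we can take $|\mathcal Z|\le CN^2$. Let $\pi(y)$ be the conditional probability of the event

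$$
E=\big\{\langle Y'-x,z-x\rangle\le\tfrac R2\|z-x\|\ \text{ for all }z\in\mathcal Z\big\}.
$$

If $R\ge2\|x\|$, there are no far points and $\pi=1$. Otherwise $R^2\ge C_1(\Lambda+v^3r^2)$. For $C_1$ large, the Gaussian tail bound then gives

$$
\pi(y)\le e^{-R^2/64}\le N^{-500}/V_1\quad\text{if }\|y-x\|>R,
$$

$$
1-\pi(y)\le CN^2e^{-R^2/64}\le1/2\quad\text{if }\|y-x\|\le R/4 .
$$

The first line uses the point of $\mathcal Z$ nearest to $y$, and the second is a union bound. On the domain of (4.9), $\|y-x\|^2\le801v^3r^2\le R^2/16$. So in both cases this domain lies in the ball of radius $R$ about $x$, and $\pi\ge1/2$ on it.

Consider the statistic $S=\mathbf 1_E\,\bar g(Y'')$. For every $y\in\Gamma\cup\Gamma'$, its conditional mean is within $2N^{-500}$ of

$$
\mathbf 1\{\|y-x\|\le R\}\,\pi(y)\,\Phi(\Delta_A)\,e^{-T\Delta_B}.
$$

By (4.9) and (4.10),

$$
2V_1\mathrm{TV}(x,x')\ge\mathbb E_xS-\mathbb E_{x'}S\ge\frac I2-\frac I{100}-4N^{-500}\ge\frac{N^{-346}}4 .
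$$

Since $\Lambda\ge\log N$, the proposition follows. ∎

The next lemma removes the assumption of equal moduli.

**Lemma 4.3.** *Let $x,x'\in\mathbb C^K$ have norms at most $\sqrt n$, where $n\ge1$. There is $x''$ with $|x''_k|=|x_k|$ for all $k$ and*

$$
\max\big(\|x'-x''\|,\ \mathrm{TV}(x,x'')\big)\le C\sqrt{Kn}\ \mathrm{TV}(x,x')^{1/4}.
$$

*Proof.* Give $x''$ the moduli of $x$ and the arguments of $x'$. Apply (4.1) to $|y_k|^2$, whose mean under $P_x$ is $|x_k|^2+2$. This gives

$$
(|x_k|-|x'_k|)^2\le\big||x_k|^2-|x'_k|^2\big|\le Cn\,\mathrm{TV}(x,x')^{1/2}.
$$

Sum over $k$, and use $\mathrm{TV}(x,x'')\le\mathrm{TV}(x,x')+\|x'-x''\|$. ∎

### 4.4. Proof of Proposition 3.1

Put $r^2=n\psi_n(L)$ and $K=\lceil(n/r^2)^{1/(2s)}\rceil$. By (3.1), the numbers $n$, $K$ and $1/r$ are at most $e^{CL}$.

Truncation to $K$ frequencies moves $x$ and $x'$ by at most $r$ each, and does not increase the total variation. We may therefore assume that $x,x'\in\Theta_n\cap\mathbb C^K$ and $\rho(x,x')\ge4r$. Take $x''$ from Lemma 4.3. If $\|x'-x''\|>r$, that lemma already gives $\mathrm{TV}(x,x')\ge e^{-CL}$. Otherwise $\rho(x,x'')\ge3r$, and by the same lemma it suffices to prove that

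$$
\mathrm{TV}(x,x'')\ge e^{-CL}. \tag{4.11}
$$

*Case 1: $L\le L_*$.* Let $u=L/\ell\in[16,n]$, so that $r^2=\ell/(u\log^2(eu))$. We apply Proposition 4.1 with $N=(en)^C$ and $v=u^{1/4}$. Then $M\asymp\ell/\log(eu)$ and $M/r\asymp\sqrt L$. For $R=C_2\sqrt L$ with $C_2\ge1$,

$$
\Lambda+v^3r^2\lesssim C_2L+\ell u^{3/4}\log(eu)\lesssim C_2L,
$$

where the implied constants do not depend on $C_2$. The condition $R^2\ge C_1(\Lambda+v^3r^2)$ thus holds for $C_2$ large, and (4.11) follows.

From now on $L>L_*$. Put $D=L/\log(eL/L_*)\in[L_*,L]$. Then $r^2=nD^{-2\bar s}$, and $n$, $K$ and $1/r$ are at most $L^C$. Since $Dr^2=(L_*/D)^{2\bar s-1}$, we have

$$
D\log\Big(e+\frac1{Dr^2}\Big)\lesssim L. \tag{4.12}
$$

*Case 2: $L>L_*$ and $\|x\|\le2Dr$.* We apply Proposition 4.1 with $N=L^C$, $v=L^{1/4}$ and $R=4Dr\ge2\|x\|$. Now $M$ is a constant. By (4.12), $\Lambda\lesssim L+L^{3/4}\log^2L\lesssim L$, which gives (4.11).

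*Case 3: $L>L_*$ and $\|x\|>2Dr$.* If $s\le1$, then $D^2r^2=n\ge\|x\|^2$. So in this case $s>1$ and $K=\lceil D\rceil\le2D$. We shall test the relations one at a time.

Let $w_k=|x_k|^2/r^2$ and $D_0=D^{1-1/s}$. The constraint $\sum_kk^{2s}w_k\le D^{2s}$ gives $\sum_{k>D_0}w_k\le D^2$, and therefore $\sum_{k\le D_0}w_k>3D^2$. Since $\sum_hh^{-2}<3$, there are $h\ge1$ and a set $B$ of $h$ frequencies $k\le D_0$, all with $w_k\ge D^2/h^2$. Put

$$
\kappa=\max B,\qquad g=\gcd B\le\kappa/h,\qquad A=\{k:w_k\ge1/K\}\supset B.
$$

Write $x''_k=x_ke^{i\phi_k}$. After shifting $x''$, we may suppose that $\phi_\kappa=0$.

Let $H$ be the subgroup of $\mathbb Z/\kappa\mathbb Z$ generated by $A$. The subgroup generated by $B$ has index at most $g$ in $H$. Each $z\in H$ is thus a sum of fewer than $g$ elements of $A$ and fewer than $\kappa$ elements of $B$. Fix such a sum, and let $m(z)\in\mathbb N^A$ be its vector of multiplicities. Then $\|m(z)\|_1\le2\kappa-2$ and $\sum_kk\,m_k(z)\le(g-1)K+\kappa^2$.

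For $z\in H$ and $k\in A$, there is an integer $q$ such that

$$
m=m(z)+\mathbf e_k-m(z+k)-q\,\mathbf e_\kappa
$$

is a relation. We have $|q|\le(gK+\kappa^2)/\kappa\le2D/h+D_0$. Hence

$$
\sum_{l\ne\kappa}|m_l|\le4D_0,\qquad|m_\kappa|\le2D/h+5D_0 .
$$

Consider the statistic

$$
T_m=\prod_{m_l>0}(y_l/x_l)^{m_l}\prod_{m_l<0}(\bar y_l/\bar x_l)^{|m_l|}.
$$

Its mean is $1$ under $P_x$ and $e^{im\cdot\phi}$ under $P_{x''}$. For an integer $p\ge0$,

$$
\mathbb E|1+\xi_l/x_l|^{2p}=\sum_j\binom pj^2j!\Big(\frac2{|x_l|^2}\Big)^j\le\Big(1+\frac{2p}{|x_l|^2}\Big)^p .
$$

So, under both laws,

$$
\log\mathbb E|T_m|^2\le\sum_l|m_l|\log\big(1+2|m_l|/|x_l|^2\big).
$$

On $A$ we have $|x_l|^2\ge r^2/K\ge L^{-C}$. The terms with $l\ne\kappa$ thus contribute $\lesssim D_0\log L\lesssim L$, and so does the term $l=\kappa$ if $|m_\kappa|\le10D_0$. If $|m_\kappa|>10D_0$, then $|m_\kappa|\le4D/h$. By (4.12), this term is then at most

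$$
\frac{4D}h\log\Big(1+\frac{8h}{Dr^2}\Big)\lesssim L .
$$

Set $F(z)=e^{im(z)\cdot\phi}$. Inequality (4.1) now gives, for all $z\in H$ and $k\in A$,

$$
|F(z)e^{i\phi_k}-F(z+k)|=|e^{im\cdot\phi}-1|\le\delta,\qquad\text{where }\delta=e^{CL}\,\mathrm{TV}(x,x'')^{1/2}.
$$

Expand $F$ in the characters $\chi$ of $H$. The Parseval identity gives

$$
\sum_\chi|\hat F(\chi)|^2=1,\qquad\sum_\chi|\hat F(\chi)|^2\,|e^{i\phi_k}-\chi(k)|^2\le\delta^2\quad(k\in A).
$$

Some character therefore satisfies $\sum_{k\in A}|x_k|^2|e^{i\phi_k}-\chi(k)|^2\le n\delta^2$. It extends to $\mathbb Z/\kappa\mathbb Z$, so it has the form $\chi(k)=e^{-ik\theta}$. It follows that

$$
9r^2\le\rho^2(x,x'')\le n\delta^2+4\sum_{k\notin A}|x_k|^2\le n\delta^2+4r^2 .
$$

Thus $\delta^2\ge5r^2/n$, which proves (4.11). ∎

### 4.5. The lower bounds

We use moment matching as in [3], where a pair with two frequencies also appears. Part (ii) below adapts the classical averaging construction of lattices modulo a prime.

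**Lemma 4.4.** *Let $D\ge2$ be an integer and $W>0$.*

*(i) There are $x,x'$ supported on $\{1,D\}$, both with squared moduli $W$ and $W/D^2$, such that*

$$
\rho^2(x,x')\ge4W/D^2,\qquad\mathrm{TV}(x,x')\le(2eW/D)^{D/2}.
$$

*(ii) For every integer $1\le M\le D$, there are $x,x'$ of squared norm $W$, supported on frequencies at most $(8eD/M)^M$, such that*

$$
\rho^2(x,x')\ge c_0WM^2/D^2,\qquad\mathrm{TV}(x,x')\le(eW/D)^{D/2}.
$$

*Here $c_0>0$ is an absolute constant.*

*Proof.* Suppose that $x$ and $x'$ have equal moduli, and that their support carries no nonzero relation of length at most $D$. A monomial in the coordinates and their conjugates has mean zero on an orbit unless the differences of its exponents form a relation. Hence the moment tensors $T_d=\int(S_\theta x)^{\otimes d}d\theta$ and $T'_d=\int(S_\theta x')^{\otimes d}d\theta$ agree for $d\le D$. Expanding $\mathbb E_0\,p_xp_{x'}=\iint e^{\langle S_\theta x,S_{\theta'}x'\rangle}d\theta\,d\theta'$ and the two similar terms, we get

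$$
4\,\mathrm{TV}^2(x,x')\le\mathbb E_0(p_x-p_{x'})^2=\sum_{d>D}\frac{\|T_d-T'_d\|^2}{d!}\le4\sum_{d>D}\frac{\|x\|^{2d}}{d!}.
$$

If $\|x\|^2\le D$, this gives $\mathrm{TV}(x,x')\le(e\|x\|^2/D)^{D/2}$. The same bound is trivial if $\|x\|^2>D$.

(i) Take $x_1=x'_1=\sqrt W$ and $x_D=-x'_D=\sqrt W/D$. Every nonzero relation on $\{1,D\}$ has length at least $D+1$. Since $|1-e^{iD\theta}|\le D|1-e^{i\theta}|$,

$$
\|x'-S_\theta x\|^2\ge\frac W{D^2}\big(|1-e^{iD\theta}|^2+|1+e^{iD\theta}|^2\big)=\frac{4W}{D^2}.
$$

(ii) The number of $m\in\mathbb Z^M$ with $\|m\|_1\le D$ is at most $2^M\binom{D+M}M\le(4eD/M)^M$. Choose a prime $P$ with $(4eD/M)^M<P\le(8eD/M)^M$. In particular $P>D$.

Draw $k_1,\dots,k_M$ uniformly modulo $P$. Each nonzero $m$ as above satisfies $\sum_lm_lk_l\equiv0$ with probability $1/P$. So there is a choice for which none of these congruences holds. Since $D\ge2$, the $k_l$ are then distinct elements of $\{1,\dots,P-1\}$. We add the frequency $k_0=P$. The resulting set carries no nonzero relation of length at most $D$.

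Put $x_{k_l}=\sqrt{W/(M+1)}$ and $x'_{k_l}=x_{k_l}e^{i\phi_l}$, with independent uniform phases $\phi_l$. Let $\delta=e^{-8}P^{-1/M}/9$. If $\rho^2(x,x')\le W\delta^2$, then some $\theta$ in a grid of step $\delta/P$ satisfies

$$
\sum_{l=0}^M|e^{i\phi_l}-e^{ik_l\theta}|^2\le4(M+1)\delta^2 .
$$

The grid has at most $8P/\delta$ points. Since $\mathbb E\exp(-|e^{i\phi_l}-1|^2/\delta^2)\le\delta$, the Chernoff bound shows that each point satisfies the inequality with probability at most $(e^4\delta)^{M+1}$. The total probability is at most $8e^4P(e^4\delta)^M<1$. For some choice of the phases, therefore, $\rho^2(x,x')>W\delta^2\ge c_0WM^2/D^2$. ∎

The maximal risk over the shifts is at least the risk under independent uniform shifts. Le Cam's two-point method thus gives

$$
J\,\mathrm{TV}(x,x')\le\tfrac12\quad\Longrightarrow\quad\inf_{\hat x}\max_{z\in\{x,x'\}}\ \sup_{\theta_1,\dots,\theta_J}\mathbb E\rho^2(\hat x,z)\ge\frac{\rho^2(x,x')}{16}. \tag{4.13}
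$$

**Proposition 4.2.** *With $L=\log(eJ)$, we have $\mathcal R(n,J)\gtrsim(nJ)^{-2s/(2s+1)}+\psi_n(L)$.*

*Proof.* For the first term, let $K=\lceil(nJ)^{1/(2s+1)}\rceil$ and $\delta^2=2^{-2s-1}/J$. Draw $x$ uniformly from $\{0,\delta\}^K\subset\Theta_n$, and set all shifts to zero. We have $\rho^2(\hat x,x)\ge\sum_k(|\hat x_k|-x_k)^2$. Since $J\delta^2\le1$, each coordinate has Bayes risk $\gtrsim\delta^2$. Hence $\mathcal R(n,J)\gtrsim K\delta^2/n\gtrsim(nJ)^{-2s/(2s+1)}$.

For the second term, by (4.13), it suffices to find $x,x'\in\Theta_n$ with $\mathrm{TV}(x,x')\le e^{-L}$ and $\rho^2(x,x')\gtrsim n\psi_n(L)$. Fix $c_1\in(0,1)$ such that

$$
c_1\big(2+\log(24e/c_1)\big)\le\frac1{8\bar s}.
$$

Put $\gamma=c_1/2\le1/(2\bar s)$. Let $n_0$ be a large constant, so that in particular $\ell\le n^\gamma\le L_*$ for $n\ge n_0$.

*Case 1: $n\ge n_0$ and $L\le n^\gamma$.* Let $\bar L=\max(L,\ell)$. We use Lemma 4.4(ii) with

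$$
D=\lceil2\bar L\rceil,\qquad W=D/e^2,\qquad M=\Big\lfloor\frac{c_1\ell}{\log(e\bar L/\ell)}\Big\rfloor .
$$

For $n_0$ large, $1\le M\le D$. The function $t\mapsto t\log(8eD/t)$ increases on $(0,D]$, so

$$
M\log(8eD/M)\le c_1\ell\big(2+\log(24e/c_1)\big)\le\ell/(8\bar s).
$$

The frequencies are thus at most $(en)^{1/(8\bar s)}$, and $\sum_kk^{2s}|x_k|^2\le W(en)^{1/4}\le n$. Moreover $\mathrm{TV}\le e^{-D/2}\le e^{-L}$ and $\rho^2\gtrsim M^2/D\gtrsim n\psi_n(L)$.

In the next two cases we use Lemma 4.4(i). Its pair lies in $\Theta_n$ as soon as $2WD^{2\bar s-2}\le n$.

*Case 2: $n\ge n_0$ and $n^\gamma<L\le L_*$.* Here $n\psi_n(L)\lesssim1/L$. Take $D=\lceil2L\rceil\le3L_*$ and $W=cD$ with $c$ small. The pair lies in $\Theta_n$, and it satisfies $\mathrm{TV}\le e^{-L}$ and $\rho^2\gtrsim1/L$.

*Case 3: $L>\max(\ell,L_*)$.* Let $u=L/L_*$, and take

$$
D=\lceil4L/\log(eu)\rceil,\qquad W=nD^{2-2\bar s}/(2e^2).
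$$

Then $D\ge4L_*$, so $2eW/D\le L_*/(eD)$. Also $\log(eD/L_*)\ge\log\big(eu/\log(eu)\big)\ge\frac12\log(eu)$. Hence $\mathrm{TV}\le e^{-L}$, and $\rho^2\gtrsim nD^{-2\bar s}\gtrsim n\psi_n(L)$.

In the remaining case, $n$ and $J$ are bounded by constants, and the first term suffices. ∎

### 4.6. Proofs of Corollary 3.1 and Theorem 3.2

*Proof of Corollary 3.1.* The upper bound is Theorem 2.1. For the lower bound, take $a_j=1$ and $\upsilon_j=0$. Recall that (1.1) and (2.1) are equivalent for shapes of degree less than $n/2$.

For $n$ large and $J\le n^A$, we are in Case 1 of Proposition 4.2. Its pair has degree less than $n/2$, and it gives the term $(\log n)/n$. The hypercube in that proof gives the term $(nJ)^{-2s/(2s+1)}$ when its degree is less than $n/2$. Otherwise this term is $\lesssim n^{-2s}\le1/n$, and it is absorbed by $(\log n)/n$. ∎

*Proof of Theorem 3.2.* Put $x=z/\sigma$ and $\Lambda_0=D\log(\sigma^2D)$. Note that $D\ge\max(1/\epsilon,\log K)$.

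For the lower bound, we use Lemma 4.4(ii) with

$$
W=\sigma^{-2},\qquad M=\lfloor\log K/\log(1/\epsilon)\rfloor\ge1,
$$

and with $D'=\lfloor cM/\epsilon\rfloor$ in place of $D$. For $c$ small, the frequencies are at most $\epsilon^{-M}\le K$, and $\sigma^2\rho^2>16\epsilon^2$. For $\epsilon_0$ small, $D'\ge\max(M,e^2)$ and $D'\asymp D$. Thus $\mathrm{TV}\le(\sigma^2D')^{-D'/4}$, and (4.13) gives $\log J^*\gtrsim\Lambda_0$.

For the upper bound, let $r=\epsilon/(8\sigma)$. Suppose that $\|x\|,\|x'\|\le1/\sigma$ and $\rho(x,x')\ge4r$. We claim that $\mathrm{TV}(x,x')\ge e^{-C\Lambda_0}$. Take $x''$ from Lemma 4.3 with $n=1$. If $\|x'-x''\|>r$, the claim follows from that lemma. Otherwise we apply Proposition 4.1 to $x$ and $x''$ with

$$
N=8K,\qquad v=\epsilon^{-1/4},\qquad R=2/\sigma .
$$

In the notation of that proposition, $MR/r\asymp D$ and $M/(rR)\asymp\sigma^2D$. Also $v^3\log N\lesssim D$ and $(\log N)/r^2\lesssim\sigma^2D^3$. Hence $\Lambda\lesssim\Lambda_0$, and Lemma 4.3 again gives the claim.

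Let $\tilde x$ be the marginal likelihood estimator on a $J^{-1/2}$-net of the ball of radius $1/\sigma$. Such a net exists with at most $(3\sqrt J)^{2K}$ points, so Proposition 2.1 gives $\mathbb E\,\mathrm{TV}^2(\tilde x,x)\lesssim K\log(eJ)/J$. By the claim and the Markov inequality,

$$
\sigma^2\,\mathbb E\rho^2(\tilde x,x)\le\frac{\epsilon^2}4+e^{C\Lambda_0}\frac{K\log(eJ)}J .
$$

This is at most $\epsilon^2$ for $J=\lceil e^{C'\Lambda_0}\rceil$ with $C'$ large. ∎

## References

[1] Al-Ghattas, O., Little, A., Sanz-Alonso, D. and Sweeney, M. (2025). Functional multi-reference alignment via deconvolution. arXiv:2506.12201.

[2] Banaszczyk, W. (1993). New bounds in some transference theorems in the geometry of numbers. *Math. Ann.* **296** 625–635.

[3] Bandeira, A. S., Niles-Weed, J. and Rigollet, P. (2020). Optimal rates of estimation for multi-reference alignment. *Math. Stat. Learn.* **2** 25–75.

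[4] Barron, A. R. and Cover, T. M. (1991). Minimum complexity density estimation. *IEEE Trans. Inform. Theory* **37** 1034–1054.

[5] Bigot, J. and Gadat, S. (2010). A deconvolution approach to estimation of a common shape in a shifted curves model. *Ann. Statist.* **38** 2422–2464.

[6] Bigot, J. and Gendre, X. (2013). Minimax properties of Fréchet means of discretely sampled curves. *Ann. Statist.* **41** 923–956.

[7] Bontemps, D. and Gadat, S. (2013). Bayesian methods in the shape invariant model (II): Identifiability and posterior contraction rates on functional spaces. arXiv:1302.2044.

[8] Doss, N., Wu, Y., Yang, P. and Zhou, H. H. (2023). Optimal estimation of high-dimensional Gaussian location mixtures. *Ann. Statist.* **51** 62–95.

[9] Dou, Z., Fan, Z. and Zhou, H. H. (2024). Rates of estimation for high-dimensional multi-reference alignment. *Ann. Statist.* **52**. arXiv:2205.01847.

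[10] Ginibre, J. (1970). General formulation of Griffiths' inequalities. *Comm. Math. Phys.* **16** 310–328.

[11] Kolmogorov, A. N. and Tikhomirov, V. M. (1959). $\varepsilon$-entropy and $\varepsilon$-capacity of sets in function spaces. *Uspekhi Mat. Nauk* **14** 3–86.

[12] Lawton, W. H., Sylvestre, E. A. and Maggio, M. S. (1972). Self modeling nonlinear regression. *Technometrics* **14** 513–532.

[13] Price, T. M. (2016). An inequality for the heat kernel on an Abelian Cayley graph. arXiv:1612.07306.

[14] Regev, O. and Stephens-Davidowitz, N. (2017). An inequality for Gaussians on lattices. *SIAM J. Discrete Math.* **31** 749–757.

[15] Romanov, E., Bendory, T. and Ordentlich, O. (2021). Multi-reference alignment in high dimensions: Sample complexity and phase transition. *SIAM J. Math. Data Sci.* **3** 494–523.

[16] Vimond, M. (2010). Efficient estimation for a subclass of shape invariant models. *Ann. Statist.* **38** 1885–1912.
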